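\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\C{\mathbb C}
\def\e{\epsilon}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\osc{\operatorname{osc}}
\def\Exp{\operatorname{Exp}}
\def\cL{\mathcal L}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Pseudolocality for K\"ahler-Ricci flow]{Pseudolocality for K\"ahler-Ricci flow under a lower bound on the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g(t)$ be a bounded curvature solution to the \KR flow on a compact or complete manifold $M^n$. We prove that if $g(0)$ dominates the Euclidean metric on a single holomorphic coordinate ball of radius $r$, then $g(t)$ dominates a definite multiple of it on half the ball, for a time comparable to $r^2/n$. The constants depend only on $n$. Curvature estimates then follow from any $C^0$ upper bound for $g(0)$ on the ball. The proof compares the heat equation along the flow with holomorphic discs in the initial manifold. We also show that for each $n\ge3$ there is a complete \K manifold with $\Ric\le-1$ which admits neither a complete \KR flow nor a complete K\"ahler-Einstein metric.
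\end{abstract}

\maketitle

\section{Introduction}

This work is motivated by the question of how far the \KR flow
\begin{equation}\label{krf}
\frac{\partial g_{j\bar k}}{\partial t}=-R_{j\bar k},\qquad g(0)=g_0,
\end{equation}
on a complex manifold $M^n$ is controlled by the size of $g_0$ alone, with no information on its curvature. If $g_0$ is a complete \K metric with bounded curvature, then by Shi \cite{Shi} there is a bounded curvature solution on a maximal interval $[0,T_{g_0})$. Chau, Li and Tam \cite{CLT} proved that if $h_0$ is another such metric and $ah_0\le g_0\le bh_0$, then $T_{g_0}\ge aT_{h_0}$. For $0<t<\frac anT_{h_0}$ they also estimated $g(t)$ and its curvature in terms of $t,a,b$ and $h_0$. Chau and Lee \cite{CL} later produced solutions from all smooth \K metrics uniformly equivalent to $h_0$. These results are global, since they need a reference metric on the whole of $M$.

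The known local results ask for much more. Perelman's pseudolocality theorem \cite[\S10]{P} (see \cite{CTY} for the noncompact case and \cite{HP2} for flows with unbounded curvature) starts from a lower bound on the scalar curvature and an almost Euclidean isoperimetric inequality. The interior estimates of Sherman and Weinkove \cite{SW} assume two-sided $C^0$ bounds on $g(t)$ throughout the time interval.

Our main result is that a lower bound for the initial metric on one coordinate ball is enough. Let $B_r$ be a Euclidean ball, regarded as a holomorphic chart of $M$, and let $\omega_E=\ddb|z|^2$. There is an absolute constant $\e_0>0$ such that, for every bounded curvature solution and every time $t\le\e_0r^2/n$ at which it exists,
\begin{equation}\label{MT1}
\omega(0)\ge\omega_E\ \text{ on }B_r\quad\Longrightarrow\quad
\omega(t)\ge\frac{\omega_E}{1+C_nt/r^2}\ \text{ on }B_{r/2}.
\end{equation}
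The chart may be replaced by any proper holomorphic map from an open subset of $M$ to a ball in some $\C^N$ (Theorem \ref{t-main}). The curvature bound of the solution does not enter the constants, nor does anything outside the ball. For the same times, and for an arbitrary $\Lambda$,
\begin{equation}\label{MT2}
\omega_E\le\omega(0)\le\Lambda\omega_E\ \text{ on }B_r\quad\Longrightarrow\quad
|\Rm(g(t))|\le\frac{C_{n,\Lambda}}t\ \text{ on }B_{r/4}.
\end{equation}
For estimates at positive times it suffices that $\omega(0)\ge\omega_E$ has a bounded potential (Theorem \ref{t-higher}). So the a priori estimates of \cite{CLT} have a purely local form.

The Fubini-Study metric shows that the order $r^2/n$ is optimal. The chart cannot be replaced by an immersed ball, because a sphere made from a long thin flat cylinder disappears in a very short time; compare \cite{T}. There is no Riemannian analogue of \eqref{MT2}, as one sees by scaling down a metric on $\mathbb R^3$ which is Euclidean outside a compact set and develops a neck pinch.

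The difficulty in \eqref{MT1} is that a Euclidean cutoff function has large gradient precisely where $g(t)$ is small. If we instead evolve the cutoff by the heat equation along the flow, its gradient stays bounded, but it may drift out of the chart. We rule this out by the following inequality (Theorem \ref{t-disc}). If $u$ solves the heat equation along the flow and $\lambda>0$, then
\begin{equation}\label{MT3}
u(x,t)\le n\lambda t+\sup_f\Big(\frac1{2\pi}\int_0^{2\pi}u(f(e^{i\theta}),0)\,d\theta-\frac\lambda{2\pi}\int f^*\omega(0)\Big),
\end{equation}
where $f$ runs over the holomorphic discs centered at $x$. Informally, the heat kernel based at $(x,t)$ is a mixture of the harmonic measures of holomorphic discs whose mean initial area is $2\pi nt$. A disc of small area cannot carry much harmonic measure out of the chart, and this uses only a lower bound on $\omega(0)$.

Disc functionals go back to Poletsky \cite{Pol}. The method of deforming discs along holomorphic frames and using the second variation of their area comes from recent work on rational curves and on Kobayashi's ampleness conjecture \cite{DGX,OA1,Iw,LSWZ}. Extremal discs with an area penalty are used along a \KR flow in the proof of Yau's uniformization conjecture \cite{OA2}. We borrow these ideas. As far as we know, the inequality \eqref{MT3} and the estimate \eqref{MT1} are new. Locating the heat kernel near a center is a theme of \cite{B}.

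We do not know whether \eqref{MT1} holds for all complete solutions with unbounded curvature. It does pass to limits, and this gives complete solutions without a reference metric (Corollary \ref{c-limit}). In contrast, the other existence time estimate of \cite{CLT}, that $\Ric(g_0)\le Kg_0$ implies $T_{g_0}\ge1/K$, breaks down when the curvature is unbounded. For each $n\ge3$ we construct on a bounded domain in $\C^n$ a complete \K metric with $\Ric\le-1$ from which no complete \KR flow starts (Theorem \ref{t-ricci}). The domain is not pseudoconvex and has no complete K\"ahler-Einstein metric. Thus bounded geometry cannot be dropped from the existence theorem of Cheng and Yau \cite{CY}, and the lower Ricci bound cannot be dropped from the pseudoconvexity theorem of Mok and Yau \cite{MY}.

In \S2 we prove \eqref{MT3}. We deduce \eqref{MT1} in \S3.1 and \eqref{MT2} in \S3.2. Metrics with unbounded curvature are treated in \S4. The known results that we use are stated in the Appendix.

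\section{holomorphic discs and the heat equation}

We write $\omega=\sqrt{-1}g_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $\Box=\partial_t-\Delta_{g(t)}$. For a real $(1,1)$-form $\beta$ and a $(1,0)$-vector $v$, put $\beta(v)=\beta_{j\bar k}v^j\bar v^k$ and $|v|^2=\omega(v)$.

\begin{defn}
A solution $g(t)$ to \eqref{krf} on $M\times[0,T)$, where $M$ may be compact, is a \emph{bounded curvature solution} if it is complete and its curvature is bounded on $M\times[0,S]$ for each $S<T$. It is \emph{regular} on $[0,S]$ if in addition every covariant derivative of the curvature is bounded on $M\times[0,S]$.
\end{defn}

In this section $g(t)$ is a fixed regular solution on $[0,S]$, and constants may depend on it. Norms are taken with respect to $g(0)$ unless otherwise stated. The metrics $g(t)$ are uniformly equivalent to $g(0)$, and all their space and time derivatives are bounded in the charts of Theorem \ref{a-charts}.

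Let $D\subset\C$ be the unit disc, $dm$ the Lebesgue measure divided by $\pi$, and $\oint$ the average over $\partial D$. Let $G(z,\zeta)=\log|(1-\bar\zeta z)/(z-\zeta)|^2$ be the Green function. For $v\in C^\infty(\bar D)$,
\begin{equation}\label{green}
\int v_{z\bar z}\,dm=\frac12\oint\partial_rv,\qquad
\int G(0,z)v_{z\bar z}\,dm=\oint v-v(0).
\end{equation}
A \emph{disc} is a holomorphic map $f:D\to M$ of finite area. It is \emph{closed} if it extends holomorphically to a neighborhood of $\bar D$. For a bounded real $(1,1)$-form $\beta$, define
\begin{gather*}
A_\beta(f)=\int\beta(f')\,dm,\qquad J_\beta(f)=\int G(0,z)\beta(f')\,dm,\\
E(f)=\iint G(z,\zeta)|f'(z)|^2|f'(\zeta)|^2\,dm(z)\,dm(\zeta).
\end{gather*}
We write $A=A_{\omega(0)}$. The aim of this section is the following.

\begin{thm}\label{t-disc}
Let $u$ be a solution of $\Box u=0$ on $M\times[0,S]$ which is bounded together with all its derivatives. Then for $x\in M$, $t\in[0,S]$ and $\lambda>0$,
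$$
u(x,t)\le n\lambda t+\sup_f\Big(\oint u(f,0)-\lambda A(f)\Big),
$$
where the supremum is over closed discs with $f(0)=x$.
\end{thm}

We will prove this by a maximum principle on the space of discs. A maximizing disc need not exist, so we need deformations which are uniform over nearly maximizing discs. The energy $E$ serves to prevent these discs from bubbling.

\subsection{preliminary estimates}

For a function $k$ on $D$, put
$$\|k\|_*=\|k\|_{L^2(D)}+\sup_D(1-|z|^2)|k|.$$

\begin{lem}\label{l-energy}
\begin{enumerate}
\item $\int G(z,\zeta)|k(\zeta)|^2dm(\zeta)\le C\|k\|_*^2$ for all $z\in D$.
\item For each $L$ there is $V$ such that every closed disc with $A(f)+E(f)\le L$ satisfies $\|f'\|_*\le V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Where $G(z,\cdot)\le1$ we use the $L^2$ norm. On the remaining set, $|k|^2dm$ is at most $\|k\|_*^2$ times the invariant measure $(1-|\zeta|^2)^{-2}dm$. The integral of $G(z,\cdot)$ over that set against this measure is finite and independent of $z$.

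(2) Since $A$ and $E$ are invariant under automorphisms of $D$, it is enough to bound $|f'(0)|$. By Theorem \ref{a-discs}(2), if $|f'(0)|$ is large and $\rho=C/|f'(0)|$, then $\int_{|z|<\rho}|f'|^2dm\ge c>0$. We have $G\ge2\log\frac{1-\rho^2}{2\rho}$ when $|z|,|\zeta|<\rho$. So $E(f)\le L$ bounds $\rho$ from below.
\end{proof}

The boundary statement in the next proof is known; see \cite{PK}, and \cite{BB} for duality arguments of this kind.

\begin{lem}\label{l-dbar}
If $k\in C^\infty(D)$ and $\|k\|_*<\infty$, there is $\xi\in C^\infty(D)$ with
$$\xi_{\bar z}=k,\qquad \xi(0)=0,\qquad \sup_D|\xi|+\|d\xi\|_{L^2}\le C\|k\|_*.$$
\end{lem}

\begin{proof}
Let $X$ be the space of continuous functions on $\partial D$ with finite norm $\sup|\gamma|+(\sum|l||\hat\gamma(l)|^2)^{1/2}$. Let $H$ be the subspace of $H^{1/2}(\partial D)$ consisting of the series with only negative frequencies. We claim that the projection $X\to H$ is onto. It suffices to show that its adjoint is bounded below.

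Consider a functional $\gamma\mapsto\sum_{l>0}c_l\hat\gamma(-l)$ of norm at most $1$ on $X$. By the Hahn-Banach theorem there are a measure $\mu$ with $\|\mu\|\le1$ and numbers $b_l$ with $\sum_{l\ne0}|b_l|^2/|l|\le1$, such that $\hat\mu(l)+b_l$ equals $c_l$ for $l>0$ and $0$ for $l<0$. The sums $\sum_{0<|l|\le N}e^{il\theta}/l$ are uniformly bounded, and hence
$$\Big|\sum_{0<|l|\le N}\frac{|\hat\mu(l)|^2}l\Big|\le C.$$
The terms with $l<0$ contribute at most $1$ in absolute value. Thus $\sum_{l>0}|\hat\mu(l)|^2/l\le C+1$, and so $\sum_{l>0}|c_l|^2/l\le C'$. This proves the claim.

The Cauchy transform of $k$ solves $\xi_{\bar z}=k$ with $\|\xi\|_{W^{1,2}(D)}\le C\|k\|_{L^2}$, and its trace lies in $H^{1/2}$. By the claim and the open mapping theorem, after subtracting a holomorphic function we have
$$\|d\xi\|_{L^2}+\|\xi\|_{L^\infty(\partial D)}\le C\|k\|_{L^2}.$$
The Poincar\'e inequality with boundary term now bounds $\|\xi\|_{L^2(D)}$, and the Cauchy-Pompeiu formula gives $|\xi(0)|\le C\|k\|_*$. The three quantities $\|d\xi\|_{L^2}$, $\|\xi\|_{L^\infty(\partial D)}$ and $\sup(1-|z|^2)|\xi_{\bar z}|$ used here are invariant under automorphisms of $D$. So the same bound holds at every point. Finally subtract $\xi(0)$.
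\end{proof}

\begin{lem}\label{l-exp}
There are $r_0>0$ and a smooth map $(p,v)\mapsto\Exp_p(v)\in M$, defined for $v\in T^{1,0}_pM$ with $|v|<r_0$, which is holomorphic in $v$. In the charts of Theorem \ref{a-charts} its derivatives are uniformly bounded and $\Exp_p(v)=p+v+O(|v|^2)$.
\end{lem}

\begin{proof}
By translating countably many charts, we may assume that the chart $\kappa_y$ centered at $y$ depends measurably on $y$. Work in one chart $\kappa$, with the distance $d$ and volume $dV$ of $\kappa^*g(0)$. For $y$ near $0$, let $\tau_y$ be the lift defined by $\kappa_{\kappa(y)}\circ\tau_y=\kappa$ and $\tau_y(y)=0$. It is holomorphic on a ball of uniform size about $y$, with uniform bounds on $d\tau_y$ and its inverse. Let $\chi\ge0$ be a cutoff with small support, equal to $1$ near $0$. For $p,q$ near $0$, put
$$
L_p(q)=\frac{\int\chi(d(p,y))\,(d\tau_y)_p^{-1}\big(\tau_y(q)-\tau_y(p)\big)\,dV(y)}{\int\chi(d(p,y))\,dV(y)}\in T_p^{1,0}.
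$$
This is holomorphic in $q$ and smooth in $(p,q)$ with uniform bounds, and $L_p(q)=q-p+O(|q-p|^2)$. The formula is invariant under the transition maps between charts, which are holomorphic local isometries. So $\kappa\circ L_p^{-1}$ does not depend on $\kappa$, and we take it as $\Exp_{\kappa(p)}$.
\end{proof}

\subsection{deformations of discs}

Let $f$ be a closed disc and $t\in[0,S]$. By Theorem \ref{a-discs}(1), $f^*T^{1,0}M$ has a holomorphic frame $\sigma_1,\dots,\sigma_n$ which is smooth on $\bar D$ and $g(t)$-unitary on $\partial D$. Let $H$ be its Gram matrix with respect to $g(t)$. Since $H=I$ on $\partial D$, we have $\partial_r\tr H=\partial_r\log\det H$ there. By \eqref{green},
\begin{equation}\label{trace}
\int(\tr H)_{z\bar z}\,dm=\frac12\oint\partial_r\tr H=\int(\log\det H)_{z\bar z}\,dm=-A_{\Ric(g(t))}(f).
\end{equation}

\begin{lem}\label{l-deform}
For each $V$ there is $r>0$ with the following property. If $\|f'\|_*\le V$, then for each $j$ there is a holomorphic map $F_j:D\times\{|w|<r\}\to M$ with
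$$F_j(\cdot,0)=f,\qquad F_j(0,w)=f(0),\qquad \partial_wF_j(z,0)=z\sigma_j(z).$$
If $\beta$ is bounded with all its derivatives, then $A_\beta$, $J_\beta$ and $E$, evaluated on $F_j(\cdot,w)$, are $C^3$ functions of $w$ which may be differentiated under the integral sign. Their $C^3$ norms are bounded in terms of $V$ and the bounds for $\beta$, independently of $f$ and $t$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $V$. A holomorphic section $\sigma$ of $f^*T^{1,0}M$ or of its dual satisfies $(\log|\sigma|_{g(t)}^2)_{z\bar z}\ge-C|f'|^2$. By Lemma \ref{l-energy}(1) and the maximum principle, the frame and its dual frame are uniformly bounded on $D$. The Bochner formula gives
$$(\tr H)_{z\bar z}\ge\sum_l|\nabla\sigma_l|_{g(t)}^2-C|f'|^2,$$
where $\nabla$ is the connection of $g(t)$. So $\|\nabla\sigma_l\|_{L^2}\le C$ by \eqref{trace}.

For $\xi$ in a ball $\{|\xi|<r_1\}\subset\C^n$ of small uniform radius, put
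$$\mathcal E(z,\xi)=\Exp_{f(z)}\Big(\sum_l\xi^l\sigma_l(z)\Big).$$
This is holomorphic in $\xi$, and $\partial_\xi\mathcal E$ has a uniformly bounded inverse. A map $z\mapsto\mathcal E(z,\xi(z))$ is holomorphic exactly when
\begin{equation}\label{cr}
\xi_{\bar z}=B(z,\xi),\qquad B=-(\partial_\xi\mathcal E)^{-1}\partial_{\bar z}\mathcal E.
\end{equation}
As $f$ and the $\sigma_l$ are holomorphic, in a chart we have $\partial_{\bar z}\mathcal E=(\partial_{\bar p}\Exp)\overline{f'}$. By Lemma \ref{l-exp}, $B$ is holomorphic in $\xi$ and $|B(z,\xi)|\le C|f'(z)||\xi|^2$.

We solve \eqref{cr} by a series $\xi=\sum_{l\ge1}w^l\xi_l(z)$ with $\xi_1=ze_j$. For $l\ge2$, the coefficient of $w^l$ in $B(z,\xi)$ involves only $\xi_1,\dots,\xi_{l-1}$. Let $\xi_l$ be the solution given by Lemma \ref{l-dbar} with this coefficient as right hand side. Put $x_l=\sup|\xi_l|+\|d\xi_l\|_{L^2}$. By the Cauchy estimates for $B$ and the bound $\|f'\|_*\le V$, the $x_l$ are dominated inductively by the Taylor coefficients of the solution of
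$$X(w)=Cw+\frac{CX(w)^2}{1-CX(w)},\qquad X(0)=0,$$
for some large $C$. This solution is analytic near $0$. Hence $\sum x_l(2r)^l\le r_1/2$ for a uniform $r>0$.

For $|w|<2r$ the sum $\xi$ is a continuous $W^{1,2}$ solution of \eqref{cr}. Therefore $F=\mathcal E(z,\xi(z,w))$ is holomorphic in $z$. It is also holomorphic in $w$, and it has the three stated properties.

Fix $z$ and work in the chart centered at $f(z)$. For $|w|<2r$, the chain rule gives
$$|F_z(z,w)|\le C\Big(|f'|+\sum_l|\nabla\sigma_l|+\sum_l(2r)^l|d\xi_l|\Big)(z),$$
and the right side is bounded in $L^2(D)$. Also $f$, and hence $F(\cdot,w)$, lifts to this chart on a disc of radius $c(1-|z|)$ about $z$. This gives $|F_z|\le C/(1-|z|)$. Taking the smaller of the two bounds, we get $|F_z(z,w)|\le k(z)$ with $\|k\|_*\le C$. By the Cauchy estimates in $w$, the $w$-derivatives of $\beta(F_z)$ and of $|F_z|^2$ up to order three are bounded by $Ck^2$ for $|w|<r$. The last two assertions follow from Lemma \ref{l-energy}(1).
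\end{proof}

For a functional $\Psi$ on discs, put
$$\cL\Psi=\sum_{j=1}^n\partial_w\partial_{\bar w}\Psi(F_j(\cdot,w))\big|_{w=0}.$$

\begin{lem}\label{l-second}
If $\beta$ is closed and bounded with all its derivatives, then
$$
\cL A_{\omega(t)}=n-A_{\Ric(g(t))}(f),\qquad
\cL J_\beta=\oint(\tr_{g(t)}\beta)(f),\qquad
\cL E\le CA(f),
$$
where $C$ does not depend on $V$.
\end{lem}

\begin{proof}
Let $F=F_j$ and $s=z\sigma_j$. Using a local potential for $\beta$, we see that at $w=0$,
\begin{equation}\label{swap}
\partial_w\partial_{\bar w}\,\beta(F_z)=(\beta(s))_{z\bar z},\qquad
\partial_w\,\beta(F_z)=\partial_z\big(\beta_{k\bar l}s^k\overline{f'^l}\big).
\end{equation}
The right sides are smooth on $\bar D$. By \eqref{green} and \eqref{trace},
$$\cL A_{\omega(t)}=\frac12\oint\partial_r(|z|^2\tr H)=n-A_{\Ric(g(t))}(f).$$
The formula for $\cL J_\beta$ follows from \eqref{green}, since $s(0)=0$ and the frame is unitary on $\partial D$.

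For $E$, put $\alpha=|f'|^2$ and $b=\langle s,f'\rangle_{g(0)}$. Let $U$ and $W$ vanish on $\partial D$ and solve $U_{z\bar z}=-\alpha$ and $W_{z\bar z}=-b_z$. By \eqref{swap}, at $w=0$,
$$\frac12\partial_w\partial_{\bar w}E=\int U\,(|s|^2)_{z\bar z}\,dm+\int W\,\overline{b_z}\,dm.$$
We have $-\partial_rU\ge0$ on $\partial D$ and $\frac12\oint(-\partial_rU)=A(f)$. By Green's identity, the first term is therefore at most
$$-\int|s|^2\alpha\,dm+A(f)\max_{\partial D}|s|^2.$$
Integrating by parts, the second term equals both $\int|W_{\bar z}|^2dm$ and $-\int W_{\bar z}\bar b\,dm$. So it is at most $\int|b|^2dm\le\int|s|^2\alpha\,dm$. The interior integrals cancel, and $|s|^2\le C$ on $\partial D$ because $g(t)$ is equivalent to $g(0)$.
\end{proof}

\subsection{the maximum principle}

\begin{proof}[Proof of Theorem \ref{t-disc}]
Let $m_0$ be the supremum in the statement, and fix $\e>0$. For $\delta>0$, $t\in[0,S]$ and discs with $f(0)=x$, define
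$$
\Phi(t,f)=u(x,t)+J_{\ddb u(t)}(f)-\lambda A_{\omega(t)}(f)-\delta E(f)-(n\lambda+\e)t.
$$
For a closed disc the first two terms add up to $\oint u(f,t)$. For any disc, $\Phi(t,f(\rho\,\cdot))\to\Phi(t,f)$ as $\rho\uparrow1$. So $\mu=\sup\Phi$ is finite and may be computed with closed discs. We will show that $\mu\le m_0$ if $\delta$ is small. The theorem then follows by taking the constant disc and letting $\e\to0$.

Suppose that $\mu>m_0$. For small $\theta\in(0,1)$, choose $t$ and a closed disc $f$ with $\Phi(t,f)>\mu-\theta$. Since $\mu\ge u(x,0)$,
$$\lambda A_{\omega(t)}(f)+\delta E(f)\le2\sup|u|+1.$$
Thus $A(f)\le A_1$, with $A_1$ independent of $\delta$ and $\theta$. By Lemma \ref{l-energy}(2), $\|f'\|_*\le V$ with $V$ independent of $\theta$.

The first two time derivatives of $\Phi(\cdot,f)$ are bounded in terms of $A_1$, and $\Phi(0,f)\le m_0$. So $t$ stays away from $0$ as $\theta\to0$. From $\Phi(t-\sqrt\theta,f)\le\mu$ we get $\partial_t\Phi\ge-C\sqrt\theta$ at $(t,f)$. Next, average the inequality $\Phi(t,F_j(\cdot,w))\le\mu$ over the circle $|w|=\theta^{1/3}$. The $C^3$ bounds of Lemma \ref{l-deform} give $\cL\Phi\le C\theta^{1/3}$. The constants in these two inequalities do not depend on $\theta$, so
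$$(\partial_t-\cL)\Phi\ge-o(1)\quad\text{as }\theta\to0.$$

On the other hand $\partial_tA_{\omega(t)}=-A_{\Ric(g(t))}$, so Lemma \ref{l-second} gives
$$(\partial_t-\cL)A_{\omega(t)}=-n.$$
By the same lemma and $\Box u=0$, the first two terms of $\Phi$ together contribute nothing to $(\partial_t-\cL)\Phi$. Hence
$$(\partial_t-\cL)\Phi=-\e+\delta\cL E\le-\e+C\delta A_1,$$
with $C$ independent of $\delta$. If $C\delta A_1<\e$, we reach a contradiction as $\theta\to0$.
\end{proof}

\section{local estimates}

\subsection{$C^0$ estimates}

\begin{thm}\label{t-main}
There are an absolute constant $\e_0\in(0,1)$ and constants $C_n$ with the following property. Let $g(t)$ be a bounded curvature solution on $M^n\times[0,T)$. Let $\phi:\Omega\to B_r\subset\C^N$ be a proper holomorphic map from an open set $\Omega\subset M$, and suppose that $\omega(0)\ge\phi^*\omega_E$ on $\Omega$. Then
$$\omega(t)\ge\frac{\phi^*\omega_E}{1+C_nt/r^2}\quad\text{on }\phi^{-1}(B_{r/2})$$
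for all $t<T$ with $t\le\e_0r^2/n$.
\end{thm}

The hypothesis is used through the next lemma, which is a local form of an inequality of Alexander, Taylor and Ullman \cite{ATU}.

\begin{lem}\label{l-area}
Let $\phi$ be as above, $x\in\Omega$, $p=\phi(x)$ and $0<\rho<r-|p|$. Put $d=\min(|\phi-p|,\rho)$ on $\Omega$ and $d=\rho$ elsewhere. Then every closed disc with $f(0)=x$ satisfies
$$\oint d(f)^2\le C_0A(f),$$
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Since $\phi$ is proper, $v=d\circ f$ is Lipschitz on $\bar D$. Moreover $|\nabla v|\le|f'|$ almost everywhere, so $\int|\nabla v|^2dm\le A(f)$. Choose $s\in(\frac12,1)$ with $\int|\partial_\theta v(se^{i\theta})|^2d\theta\le CA(f)$. The oscillation of $v$ on $|z|=s$ is then at most $C\sqrt{A(f)}$.

Let $\mu$ be the minimum of $v$ on this circle. If $\mu>0$, then $\phi\circ f$ maps the open set $\{|z|<s,\ v<\mu\}$ properly into the ball of radius $\mu$ about $p$, and it takes the value $p$. By Theorem \ref{a-discs}(3), $\mu^2\le A(f)$. Hence $v\le C\sqrt{A(f)}$ on $|z|=s$. Finally, integration along radii gives
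$$\int_0^{2\pi}|v(e^{i\theta})-v(se^{i\theta})|^2d\theta\le CA(f).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Theorem \ref{a-shi}, the solution $g(t+s)$ is regular for $s>0$, and it satisfies the hypothesis with $(1-\delta)\phi$ in place of $\phi$, where $\delta\to0$ as $s\to0$. So we may assume that $g(t)$ is regular on $[0,S]$ for each $S<T$. By scaling we may also assume that $r=1$. The constants below do not depend on the solution or on $N$.

\emph{Step 1: a cutoff function.} Let $\chi:\C^N\to[0,1]$ be a fixed radial cutoff, equal to $1$ on $B_{5/8}$ and to $0$ outside $B_{3/4}$. Put $\eta=\chi\circ\phi\in C_c^\infty(M)$. Let $u$ be the bounded solution of $\Box u=0$ with $u(\cdot,0)=\eta$. By the Schauder estimates in the charts of Theorem \ref{a-charts}, all its derivatives are bounded on $M\times[0,S]$. The hypothesis bounds $|\partial\eta|^2_{g(0)}$ by an absolute constant $C_1$. Since $\Box|\partial u|^2_{g(t)}\le0$, the maximum principle gives
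\begin{equation}\label{grad}
|\partial u|_{g(t)}^2\le C_1.
\end{equation}

Let $x$ lie in the compact set $K=\{|\phi|\le7/8\}$, and define $d$ as in Lemma \ref{l-area} with $\rho=1/16$. Then $|\eta-\eta(x)|\le Cd$ on $M$. So for closed discs centered at $x$ and all $\lambda>0$,
$$\oint|\eta(f)-\eta(x)|\le C_2\sqrt{A(f)}\le\lambda A(f)+\frac{C_2^2}{4\lambda},$$
where $C_2$ is absolute. Applying Theorem \ref{t-disc} to $\pm u$ and optimizing in $\lambda$, we obtain
$$|u(x,t)-\eta(x)|\le C_2\sqrt{nt}\quad\text{for }x\in K.$$
Choose $\e_0$ with $C_2\sqrt{\e_0}\le1/8$, and assume from now on that $t\le\e_0/n$. Then $\psi=u-1/4$ is at least $5/8$ on $\{|\phi|\le5/8\}$ and is negative on $\partial K$.

\emph{Step 2: a first bound.} Let $e=\tr_{g(t)}\phi^*\omega_E=\sum_k|\partial\phi_k|_{g(t)}^2$. Along the flow,
$$\Box e=-|\nabla\partial\phi|^2,\qquad|\partial e|^2\le e|\nabla\partial\phi|^2,\qquad\Box|\phi|^2=-e.$$
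In particular $\Box\log e\le0$ where $e>0$. On the part of $K$ where $\psi>0$ and $e>0$, the function $Q=\log e+2\log\psi+|\phi|^2$ therefore satisfies
$$\Box Q\le\frac{2|\partial\psi|^2}{\psi^2}-e.$$
It tends to $-\infty$ at the edge of this region. At a maximum with $t>0$ we have $e\psi^2\le2C_1$ by \eqref{grad}, while $e\le n$ at $t=0$. It follows that $e\le C_3=C_3(n)$ on $\{|\phi|\le5/8\}$.

\emph{Step 3: conclusion.} Let $\ell$ be a linear functional of norm one on $\C^N$, and put $e_\ell=|\partial(\ell\circ\phi)|^2_{g(t)}$. Then $\Box e_\ell\le0$ and $e_\ell\le e$, and $e_\ell\le1$ at $t=0$. Suppose that $p=\phi(x)\in B_{1/2}$. On the compact set $\{|\phi-p|\le1/8\}$, the function
$$1+64C_3\big(|\phi-p|^2+C_3t\big)$$
is a supersolution of the heat equation which dominates $e_\ell$ on the parabolic boundary. Hence $e_\ell(x,t)\le1+64C_3^2t$. Taking the supremum over $\ell$ proves the theorem.
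\end{proof}

\subsection{higher order estimates}

Suppose that $\omega(0)=\ddb v_0$ on an open set with holomorphic coordinates. Put $v=v_0+\int_0^t\log\det g$. Then $\omega(t)=\ddb v$ and $v_t=\log\det v_{j\bar k}$. For a complete solution we have $v_{tt}=-R\le n/t$ by Theorem \ref{a-chen}. Integrating twice gives
\begin{equation}\label{vol}
t\log\det g(t)\le v(\cdot,t)-v_0+nt.
\end{equation}

\begin{lem}\label{l-vol}
If the open set contains the closed ball $\bar B(x,\rho)$, then
$$\log\det g(x,t)\le\frac1t\osc_{B(x,\rho)}v_0+n\log\frac{(n+1)t}{\rho^2}.$$
\end{lem}

\begin{proof}
The function $\psi=-(n+1)\log(1-|z-x|^2/\rho^2)+n\log((n+1)/\rho^2)$ satisfies $\det\psi_{j\bar k}=e^\psi$ and tends to infinity at the boundary of the ball. So
$$b=\sup_{B(x,\rho)}v_0+t\psi+nt(\log t-1)$$
solves $b_t=\log\det b_{j\bar k}$. For $\delta>0$, the function $v(\cdot,t)-b(\cdot,t+\delta)-\delta t$ can attain its maximum only at $t=0$. Letting $\delta\to0$ gives $v\le b$. Now apply \eqref{vol} at $x$.
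\end{proof}

\begin{thm}\label{t-higher}
Let $g(t)$ be a bounded curvature solution on $M^n\times[0,T)$, and let $B_r\subset\C^n$ be a holomorphic chart of $M$ on which $\omega(0)\ge\omega_E$. Consider times $0<t<T$ with $t\le\e_0r^2/n$.
\begin{enumerate}
\item If $\omega(0)\le\Lambda\omega_E$ on $B_r$, then on $B_{r/4}$,
$$C_0^{-1}\omega_E\le\omega(t)\le C_0\omega_E,\qquad|\nabla^k\Rm(g(t))|^2_{g(t)}\le\frac{C_k}{t^{k+2}}\quad(k\ge0),$$
where $C_k$ depends only on $n,\Lambda$ and $k$.
\item If instead $\omega(0)=\ddb v_0$ on $B_r$ with $\osc v_0\le\Lambda r^2$, then the same estimates hold for $t\ge sr^2$, with constants which depend also on $s>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume that $r=1$. By Theorem \ref{t-main}, $\omega(t)\ge c_n\omega_E$ on $B_{1/2}$. Let $x\in B_{3/8}$.

In case (1), put $\rho=\frac18\sqrt{t/\Lambda}$. By the Poincar\'e lemma and the $\bar\partial$ estimates on $B(x,2\rho)$, the form $\omega(0)$ has a potential whose oscillation on $B(x,\rho)$ is at most $C(n)\Lambda\rho^2$. Lemma \ref{l-vol} then gives $\det g(x,t)\le C(n)\Lambda^n$. In case (2), Lemma \ref{l-vol} with $\rho=1/8$ gives $\det g(x,t)\le C(n)e^{\Lambda/t}$.

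Combined with the lower bound, this bounds $\omega(t)$ from above on $B_{3/8}$. For $x\in B_{1/4}$, the curvature estimates follow by rescaling $B(x,\sqrt t/8)\times[t/2,t]$ to unit size and applying Theorem \ref{a-sw}.
\end{proof}

Since the time interval does not depend on $\Lambda$, we obtain a regularity criterion which involves only a lower bound on the metric at one time.

\begin{cor}
Let $g(t)$ be a bounded curvature solution on $M\times[0,T)$ with $T<\infty$. Suppose that for some $t_0<T$ there is a chart $B_r$ centered at $x$ on which $\omega(t_0)\ge\omega_E$, and that $T-t_0<\e_0r^2/n$. Then $g(t)$ converges smoothly to a \K metric near $x$ as $t\to T$.
\end{cor}

\begin{proof}
Decrease $r$ slightly, so that $\omega(t_0)$ is bounded on the chart. Then apply Theorem \ref{t-higher}(1) to $g(t_0+t)$, together with Theorem \ref{a-sw}.
\end{proof}

\section{unbounded curvature}

\subsection{limits of solutions}

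In the next statement, which should be compared with \cite[Theorem 3.1]{CLT}, there is no reference metric and the upper bounds may degenerate at infinity.

\begin{cor}\label{c-limit}
Let $M^n$ be a complex manifold exhausted by open sets $\Omega_i$. Let $g_i(t)$, $t\in[0,T)$, be bounded curvature solutions on manifolds $M_i$ which contain $\Omega_i$ as open subsets. Suppose that the forms $\omega_i(0)$ are locally uniformly bounded on $M$ and converge as currents to $\omega_0$. Suppose also that, for a fixed $r>0$, each point of $M$ is the center of a relatively compact chart $B_r$ on which $\omega_i(0)\ge\omega_E$ for all large $i$. Then a subsequence of $g_i(t)$ converges locally smoothly on $M\times(0,\min(T,\e_0r^2/n))$ to a complete solution of the \KR flow, and $\omega(t)\to\omega_0$ as currents when $t\to0$.
\end{cor}

\begin{proof}
Convergence follows from Theorem \ref{t-higher}(1) and Theorem \ref{a-sw}. In a chart, $\omega_i(t)-\omega_i(0)=\ddb\int_0^t\log\det g_i$, and the integrand is locally uniformly bounded. This gives the initial condition. By Theorem \ref{t-main}, the $g(t)$-ball of radius $c_nr$ about any point lies in the chart centered at that point. All these balls are thus relatively compact, and $g(t)$ is complete.
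\end{proof}

\subsection{upper bounds on the Ricci curvature}

\begin{thm}\label{t-ricci}
Let $n\ge3$, let $B$ be the unit ball of $\C^2$, and put $M=(B\setminus\{0\})\times D^{n-2}$. There is a complete \K metric $\omega_0$ on $M$ with $\Ric(\omega_0)\le-\omega_0$ such that:
\begin{enumerate}
\item for no $S>0$ is there a smooth solution to \eqref{krf} on $M\times[0,S]$ which starts from $\omega_0$ and is complete for $t>0$;
\item $M$ has no complete K\"ahler-Einstein metric.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct the metric for $n=3$, in coordinates $(z,w)$. The idea, as in Pogorelov's singular solutions of the Monge-Amp\`ere equation, is to cancel a large determinant in the $z$ directions by making the $w$ direction very small.

\emph{The base.} On $N=B\setminus\{0\}$, put
$$y=-\log|z|^2,\quad k(y)=\frac1{\log(y+3)},\quad p=-\log(1-|z|^2),\quad h=\ddb(k(y)+p).$$
We have $k'<0<k''$ and
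$$\ddb k(y)=k''\sqrt{-1}\partial y\wedge\bar\partial y+|k'|\ddb\log|z|^2\ge0.$$
Since $\int^\infty\sqrt{k''}\,dy=\infty$ and $h\ge\ddb p$, the metric $h$ is complete on $N$. Let
$$a_0=e^{k(y)+3p}/\det h.$$

We claim that $a_0$, $\partial\bar\partial a_0$ and $a_0^{-1}\partial a_0\otimes\bar\partial a_0$ are bounded with respect to $h$, together with their first two covariant derivatives. Near $\partial B$, the metric $h$ differs from the Bergman metric $\ddb p$ by a form which is smooth up to the boundary, and $\det p_{j\bar l}=e^{3p}$. So in the charts given by automorphisms of $B$, the metric $h$ is uniformly positive, and $h$ and $\log a_0$ are bounded with all derivatives.

Near a point $z_0$ close to $0$, use the coordinates $\zeta=(z-z_0)/|z_0|$ with $|\zeta|<1/2$. The matrix of $h$ in these coordinates has bounded derivatives and is at least $cy^{-3}I$. Also $a_0=|z_0|^4e^{k+3p}/\det_\zeta h$. Every quantity in the claim is therefore $O(|z_0|^4y^C)$, which tends to $0$. This proves the claim.

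\emph{The fiber.} On $D$, put $L=L_0-\log(1-|w|^2)$, $\omega_P=\ddb L$ and $\psi=-1/L$, where $L_0$ is a large constant. Then
$$
\psi_{w\bar w}=\frac{1-2|w|^2/L}{L^2(1-|w|^2)^2},\qquad
q:=\frac{|\psi_w|^2}{\psi_{w\bar w}}=\frac{|w|^2}{L^2-2|w|^2L}.
$$
The metric $\ddb\psi$ is complete, since $\int^1dr/((1-r^2)L)=\infty$. The derivatives of $|w|^2$ and $L$ of positive order are bounded with respect to $\omega_P$. Hence $\psi$ and $q$ are bounded with all their derivatives, and for $L_0$ large,
$$\ddb\log\psi_{w\bar w}=\big(2+O(L_0^{-1})\big)\omega_P\ge\omega_P.$$

\emph{The metric.} For small $\e>0$, put $a=\e a_0$ and
$$\omega=\ddb\big(k(y)+p+a\psi\big).$$
By the claim, $\omega$ lies between $\frac12$ and $2$ times $h+a\,\ddb\psi$. So it is a complete \K metric on $N\times D$, and $\omega\le2(h+\omega_P)$. Taking the Schur complement of the $w\bar w$ entry, we find
$$\det\omega=a\,\psi_{w\bar w}\det\big(h+\psi\,\partial\bar\partial a-q\,a^{-1}\partial a\otimes\bar\partial a\big).$$
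By the definition of $a$, it follows that
$$\log\det\omega=\log\e+k(y)+3p+\log\psi_{w\bar w}+\Theta,$$
where $\Theta$ and its first two covariant derivatives with respect to $h+\omega_P$ are $O(\e)$. Therefore, for small $\e$,
$$-\Ric(\omega)\ge(1-C\e)(h+\omega_P)\ge\frac14\omega.$$
Take $\omega_0=\omega/4$. For $n>3$, take the product with Poincar\'e discs satisfying $\Ric=-\omega$. In all cases $\omega_0=\ddb v_0$, where $v_0$ is bounded near the origin of $\C^n$.

\emph{Proof of} (1). Suppose that such a solution exists. Let $\hat\omega$ be the Bergman metric of a ball containing $\bar M$, and put $e=\tr_{g(t)}\hat\omega$. The bisectional curvature of $\hat\omega$ is at most a negative constant, so the Chern-Lu formula gives $\Box e\le-ce^2$. By Theorem \ref{a-chen}, $\omega(t)\ge c't\omega_E$.

Fix $t>0$, and let $v$ be the potential in \eqref{vol}. It is plurisubharmonic on $M$. Each point near the origin with $z_2\ne0$ lies on a disc $\{|z_1|\le1/2\}\subset M$, with the other coordinates fixed, whose boundary lies in a fixed compact subset of $M$. So $v(\cdot,t)$ is bounded above near the origin. By \eqref{vol}, so is $\det g(t)$. With the lower bound, this gives $\omega(t)\le C\omega_E$ near the origin, which contradicts completeness.

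\emph{Proof of} (2). The domain $M$ is bounded and is not pseudoconvex. So Theorem \ref{a-my} excludes complete metrics with nonpositive Einstein constant, and Myers' theorem excludes a positive one.
\end{proof}

\appendix

\section{}

Here we state the known results used above.

\begin{thm}[Shi \cite{Shi}]\label{a-shi}
If $g(t)$ is a bounded curvature solution on $[0,T)$, then all covariant derivatives of the curvature are bounded on $M\times[s,S]$ for $0<s<S<T$. Moreover $e^{-Ct}g(0)\le g(t)\le e^{Ct}g(0)$ on $[0,S]$, for some $C$.
\end{thm}

\begin{thm}[\cite{TY}, {\cite[Theorem 9]{WY}}]\label{a-charts}
Let $(M,g)$ be a complete \K manifold whose curvature is bounded with all its covariant derivatives. There are $\rho>0$ and, for each $y\in M$, a locally biholomorphic map $\kappa_y:B_\rho\to M$ with $\kappa_y(0)=y$, such that $\kappa_y^*g$ is equivalent to the Euclidean metric and has bounded derivatives of each order, uniformly in $y$.
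\end{thm}

\begin{thm}\label{a-discs}
\begin{enumerate}
\item A holomorphic vector bundle on a neighborhood of $\bar D$, with a smooth Hermitian metric, has a holomorphic frame on $D$ which is smooth on $\bar D$ and unitary on $\partial D$ \cite[Theorem 8.1.1]{PS}.
\item For a \K manifold with bounded curvature there are $c,C>0$ such that a holomorphic map $f$ from $\{|z|<\rho\}$ with $\int|f'|^2dm<c$ satisfies $\rho|f'(0)|<C$ \cite[\S4.3]{MS}.
\item (Lelong) If $h$ is a proper holomorphic map from an open subset of $\C$ to a ball of radius $\mu$ in $\C^N$, and its image contains the center, then $\int|h'|^2dm\ge\mu^2$ \cite[\S15]{Chi}.
\end{enumerate}
\end{thm}

\begin{thm}[Sherman-Weinkove \cite{SW}]\label{a-sw}
If a solution of the \KR flow on $B_1\times[0,\tau]$ satisfies $\Lambda^{-1}\omega_E\le\omega(t)\le\Lambda\omega_E$, then the derivatives of $g(\tau)$ of order $k$ are bounded on $B_{1/2}$ in terms of $n,k,\Lambda$ and $\tau$.
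\end{thm}

\begin{thm}[Chen \cite{Chen}; see {\cite[\S2]{HP1}}]\label{a-chen}
Let $g(t)$, $0<t\le S$, be a solution of the \KR flow by complete metrics, with no assumption on the curvature. Then $R=g^{j\bar k}R_{j\bar k}\ge-n/t$. Any smooth $e\ge0$ with $\Box e\le-ce^2$, where $c>0$, satisfies $e\le1/(ct)$.
\end{thm}

\begin{thm}[Mok-Yau \cite{MY}]\label{a-my}
A bounded domain in $\C^n$ which has a complete \K metric with $-C\omega\le\Ric(\omega)\le0$ is pseudoconvex.
\end{thm}

\end{document}
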